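\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Weak defect lines pin lattice polymers]{Arbitrarily weak defect lines pin lattice polymers with general disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $1+1$ dimensional lattice directed polymer with steps of solid-on-solid type, in an i.i.d.~environment with finite exponential moments. A defect line carrying a reward $u$ is placed along the mean direction of the polymer. We prove that at every temperature, and for almost every value of the drift, every $u>0$ pins the polymer. At a prescribed drift, including zero, the same holds if the free energy has bounded curvature there. No exact solvability is used: the fluctuation estimates are derived from translation invariance.
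\end{abstract}

\maketitle

\section{Introduction.}
\subsection{Physical Motivation}

An elastic line in a disordered plane lowers its energy by wandering in search of favorable impurities. If a straight attractive defect is added, the line must choose between that search and the reward on the defect. Examples include a domain wall in a random magnet \cite{HH} and a flux line near a columnar pin. Over a length $n$ the line is expected to wander a distance $n^{2/3}$, and so to meet the defect about $n^{1/3}$ times. Its free energy is expected to fluctuate by $n^{1/3}$ as well, so scaling does not decide whether a weak defect matters.

Numerical work of Kardar \cite{K} indicated a positive threshold $u_c$ for pinning, while later renormalization arguments \cite{TL,BK,HN} gave $u_c=0$. Alexander and Y{\i}ld{\i}r{\i}m \cite{AY} formulated the problem for general disorder and proved that $u_c=O(\beta)$ as the inverse temperature $\beta$ tends to zero. Basu, Sidoravicius and Sly \cite{BSS} proved $u_c=0$ for Poissonian and exponential last passage percolation, which solved the slow bond problem of \cite{JL}; see also \cite{SSZ}. Their proof rests on moderate deviation estimates that come from exact formulas. For first passage percolation with general weights the question is discussed in \cite{ADS}. Here we prove $u_c=0$ for lattice polymers with a general disorder law.

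\subsection{Mathematical Formulation of the Problem}

Let $P_x$ and $E_x$ refer to a random walk $S$ on $\Z$ started at $x$. We assume that its step distribution $p$ is log-concave and that, for some $J,C_0>0$,
\begin{equation}\label{tails}
 C_0^{-1}e^{-J|x|}\le p(x)\le C_0e^{-J|x|},\qquad x\in\Z .
\end{equation}
The main example is the solid-on-solid weight $p(x)\propto e^{-J|x|}$. The disorder consists of i.i.d.~mean zero variables $v(i,x)$, $(i,x)\in\Z^2$, with law $Q$ and expectation $\E$. As in \cite{AY} we assume only
\begin{equation}\label{expm}
 \E e^{\theta v(i,x)}<\infty\quad\text{for all }\theta\in\mathbb R .
\end{equation}
Fix $\beta>0$ and put $H_N(S)=\sum_{j=1}^Nv(j,S_j)$. For a \emph{tilt} $h\in(-J,J)$, a \emph{slope} $\alpha\in\mathbb R$ and a reward $u\ge0$, let
\[
 L_N(S)=\sum_{j=1}^N1_{\{S_j=\lfloor\alpha j\rfloor\}},\qquad
 Z_N^{h,u}=E_0\big[e^{\beta H_N(S)+hS_N+\beta uL_N(S)}\big],
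\]
and let $\mu_N^{h,u}$ be the corresponding quenched polymer measure. The tilt simply gives the walk a drift. By Jensen's inequality $\E\log Z_N^{h,0}$ is superadditive, so
\[
 f(h)=\lim_N\frac1N\E\log Z_N^{h,0}=\sup_N\frac1N\E\log Z_N^{h,0}
\]
exists. The function $f$ is finite and convex on $(-J,J)$, and we set $f=+\infty$ elsewhere. Where it exists, $f'(h)$ is the velocity of the polymer, and it is the slope that we give to the defect line. The \emph{quenched critical point} is
\[
 u_c^q(\beta,h)=\inf\Big\{u>0:\ \liminf_N\frac1N\E\log Z_N^{h,u}>f(h)\Big\}.
\]

Our first result concerns the model without defect, and takes the place of the exact formulas. We write $\|\cdot\|_k$ for the norm in $L^k(Q)$; the letter $k$ always denotes an even integer, $k\ge2$.

\begin{theorem}\label{diffusive}
Let $n\ge1$, $|h|<J$ and $e\in\Z$. Let $G(x)$ be either
\[
 \log E_x\big[e^{\beta H_n+h(S_n-x)}\big]\qquad\text{or}\qquad
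 \log E_x\big[e^{\beta H_n}1_{\{S_n=x+e\}}\big].
\]
There is a constant $C$, depending only on $p$, $\beta$ and $Q$, such that for all $r\ge1$,
\begin{equation}\label{incr}
 \Big\|\max_{|x|\le r}|G(x)-G(0)|\Big\|_k\le C(\sqrt{kr}+k).
\end{equation}
For the first choice of $G$ we also have, for every real $a$,
\begin{equation}\label{onept}
 \|G(0)-\E G(0)\|_k^2\le Ck\Big(k+\sum_{r\ge1}\big\|\mu_n^{h,0}(|S_n-a|\ge r/2)\big\|_{k/2}\Big).
\end{equation}
\end{theorem}

We can now state the main result.

\begin{theorem}\label{main}
Assume \eqref{tails} and \eqref{expm}, and let $\beta>0$. Then for Lebesgue almost every $h\in(-J,J)$, the defect line of slope $\alpha=f'(h)$ satisfies
\[
 u_c^q(\beta,h)=0,\qquad \liminf_N\frac1N\E\,\mu_N^{h,u}(L_N)>0\quad\text{for all }u>0 .
\]
More precisely, this holds at every $h$ for which
\begin{equation}\label{curv}
 f(h+\delta)\le f(h)+\alpha\delta+O(\delta^2)\qquad\text{as }\delta\to0 .
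\end{equation}
\end{theorem}

A convex function has a second order expansion almost everywhere, so \eqref{curv} holds for almost every $h$. To our knowledge, Theorem \ref{main} is the first proof that the threshold vanishes in a lattice polymer or percolation model with a general disorder law.

The theorem falls short of the question exactly as posed in \cite{AY} in two ways. First, we do not prove \eqref{curv} at any prescribed $h$. For symmetric $p$ and a defect on the axis, our conclusion is that $u_c^q(\beta,0)=0$ unless $\limsup_{h\to0}(f(h)-f(0))/h^2=\infty$, which would contradict the usual curvature conjecture. Second, \eqref{tails} excludes the simple random walk. It does allow walks arbitrarily close to it after an affine change of coordinates, namely $p(x)\propto e^{-J|x-1/2|}$ with $J$ large.

Several ideas come from earlier work. The plan of moving the defect line sideways and adding up gains from many scales is that of \cite{BSS}; our construction of the gains is different. Theorem \ref{diffusive} is in the spirit of the integration by parts of Gu and Quastel \cite{GQ} for the KPZ equation, where the terms involving two paths also telescope in time. We pass from such an identity to moments as in \cite{Ch}. Balancing a bound like \eqref{onept} against curvature goes back to \cite{CG,BCS} for solvable models, and our resampling step is a modification argument in the manner of \cite{vBK}. Fluctuation bounds for rotationally invariant first passage percolation were recently obtained in \cite{AB}, and \cite[Section 1.1]{KSZ} reports preliminary preprints on scaling limits for certain planar first and last passage models. We use none of these recent results.

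Below, $C$ and $c$ denote positive constants that may change from line to line.

\section{Proof of Theorem \ref{diffusive}: Diffusive Increments}

\subsection{The Transfer Matrix}
Put $K(z,y)=p(y-z)e^{h(y-z)}$ and $w_t(z)=e^{\beta v(t,z)}$. We study
\begin{equation}\label{product}
 G^x=\log\sum_{z_1,\dots,z_n}A^x(z_1)w_1(z_1)K(z_1,z_2)w_2(z_2)\cdots w_n(z_n)K(z_n,x),
\end{equation}
where either $A^x\equiv1$ (\emph{flat source}) or $A^x(z)=K(x-e,z)$ (\emph{point source}). After reversing time and reflecting space, the first $G$ of the theorem is \eqref{product} with flat source. The second is \eqref{product} with point source and one row fewer, plus a constant and the single weight at the endpoint. By \eqref{expm} these endpoint weights contribute at most $C(k+\log r)$ to \eqref{incr}. So it suffices to treat $G^x$.

We use three properties of $K$, with constants independent of $h$.
\begin{itemize}
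\item[(K1)] Moving one argument of $K$ by one site changes $K$ by a bounded factor.
\item[(K2)] $K(z,y)K(z',y')\ge K(z,y')K(z',y)$ for $z<z'$ and $y<y'$.
\item[(K3)] Call two jumps $(z,y)$ and $(z',y')$ \emph{close} if the intervals they span are within distance $2$. Then $K(z,y)K(z',y')\le CK(z,y')K(z',y)$.
\end{itemize}
Here (K2) is log-concavity, while (K1) and (K3) follow from \eqref{tails} and the triangle inequality. By the Cauchy--Binet formula, (K2) is inherited by all point-to-point partition functions.

\subsection{A Crossing Estimate}
Fix $x_1<x_2$ and a row $t\le n$. Split the product for $G^{x_i}$ just after $w_t$, as $\sum_za_i(z)b_i(z)$, and normalize $a_i$ so that this sum is $1$. Write $b_i=KB_i$. Define
\[
 W^a(z,z')=a_1(z)a_2(z')-a_1(z')a_2(z),\qquad P^a(z,z')=a_1(z)a_2(z')+a_1(z')a_2(z),
\]
and similarly for $b$ and $B$. By (K2), each $W(z,z')$ is nonnegative for $z<z'$. For jumps $\mathsf e=(z,y)$ and $\mathsf e'=(z',y')$ put
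\[
 m_t(\mathsf e,\mathsf e')=K(\mathsf e)K(\mathsf e')\big\{P^a(z,z')|W^B(y,y')|+|W^a(z,z')|P^B(y,y')\big\}.
\]
For a point source let $\pi(x_1,x_2)=1$. For the flat source let $\pi(x_1,x_2)$ be the quenched probability that two independent paths, ending at $x_1$ and $x_2$, have the first weakly to the right of the second in row $1$.

\begin{lemma}\label{crossing}
We have $\sum_{t=1}^n\sum_{\mathsf e,\mathsf e'\text{ close}}m_t(\mathsf e,\mathsf e')\le C\pi(x_1,x_2)$.
\end{lemma}

\begin{proof}
Let $\Theta_t=\sum_{z<z'}P^a(z,z')W^b(z,z')$, and define $\Theta_{n+1}$ in the same way with $w_{n+1}\equiv1$. Since $P^a(z,z')\le2a_1(z)a_2(z')$ for $z<z'$, we have $0\le\Theta_t\le2$. The value of $\Theta_t$ is unchanged if $w_t$ is moved from $a$ to $b$. Expanding $W^b$ by the Cauchy--Binet formula, we get
\[
 \Theta_{t+1}-\Theta_t=\sum_{y<y'}W^B(y,y')\Big(\sum_{z=z'}+2\sum_{z<z'}\Big)P^a(z,z')K(z,y')K(z',y).
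\]
By (K3), the terms of $m_t$ containing $W^B$, summed over close pairs, are thus at most $C(\Theta_{t+1}-\Theta_t)$. Symmetrically, the terms containing $W^a$ are bounded by the decrements of $\sum_{z<z'}W^aP^b\in[0,2]$. Summing over $t$ proves the lemma for a point source.

For the flat source $a_1$ and $a_2$ are proportional, so $W^a=0$. Moreover $\Theta_t$ is then twice the mean sign of the difference between the two paths in row $t$. Hence $\Theta_{n+1}-\Theta_1\le4\pi(x_1,x_2)$.
\end{proof}

\subsection{Shifting the Environment}
For $y\in\Z$ let $\sigma_y(z)=z-1$ if $z\le y$, and $\sigma_y(z)=z$ if $z>y$. Let $T_y$ be the matrix acting on row vectors by $aT_y=a\circ\sigma_y$, and define $T_s$ for real $s$ by linear interpolation. As $s$ runs over $\mathbb R$, $T_s$ passes from the identity to the unit shift.

Insert $T_s$ into \eqref{product}, either just before $w_t$ (position $t^-$, $1\le t\le n+1$) or just after it (position $t^+$, $1\le t\le n$). As $s$ varies, the vector $(G^{x'})_{x'\in\Z}$ traces a curve. Let $X$ be either $G^r-G^0$ or $G^0-\E G^0$, where the centering constant is held fixed. Fix $x$, and let $I(t^\pm)$ be the integral along this curve of the one-form
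\[
 \omega=X^{k-1}dG^x .
\]
Put $\hat X=(|X|\vee k)^{k-2}$, evaluated for the unmodified product. Changing $X$ by $\rho$ changes $\hat X$ by a factor of at most $e^{|\rho|}$.

\begin{lemma}\label{stokes}
We have $|\E I(1^-)-\E I((n+1)^-)|\le Ck\,\E\hat X$. If $X=G^0-\E G^0$ and $x<0$, the right side may be replaced by $Ck\,\E[\hat X\pi(x,0)]$.
\end{lemma}

\begin{proof}
We move the insertion through the product one factor at a time, applying Green's theorem. The form $d\omega$ is $(k-1)X^{k-2}$ times a sum of at most two terms $\pm dG^{x_1}\wedge dG^{x_2}$, and we use the notation of Lemma \ref{crossing} for such a pair.

Fix $t\le n$ and $y\in\Z$, and consider $s\in[y-1,y]$. Let $\xi=1+\sum_{|z-y|\le2}|v(t,z)|$. Let $m_{t,y}$ be the sum of $m_t(\mathsf e,\mathsf e')$ over the pairs in which $\mathsf e$ has an endpoint in $\{y-1,y\}$ and the span of $\mathsf e'$ meets $\{y-1,y\}$. These pairs are close, and each is counted for at most four values of $y$.

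In every modified product below, each $G^{x'}$ is within $C\xi$ of its unmodified value. Indeed, by (K1) the vectors that multiply $w_t$ on either side change by bounded factors between neighboring sites. The modifications displace each weight $w_t(z)$ by at most one site, apart from altering or deleting weights next to $y$.

\emph{From $t^+$ to $(t+1)^-$.} Replace the kernel that follows row $t$ by
\[
 (1-\theta)T_sK+\theta KT_s,\qquad (s,\theta)\in[y-1,y]\times[0,1].
\]
The matrices $T_yK$ and $KT_y$ agree on every jump whose span does not contain $y$. So the $\theta$-derivative is supported on jumps whose span meets $\{y-1,y\}$. The $s$-derivative is supported on jumps with an endpoint in $\{y-1,y\}$. Both are bounded by $CK$. Also
\[
 a_1(z)B_1(\zeta)a_2(z')B_2(\zeta')-a_1(z')B_1(\zeta')a_2(z)B_2(\zeta)
 =\tfrac12\big(P^aW^B+W^aP^B\big),
\]
with arguments $(z,z')$ and $(\zeta,\zeta')$ on the right. Hence the density of $dG^{x_1}\wedge dG^{x_2}$ on the rectangle is at most $e^{C\xi}m_{t,y}$. When we sum over $y$, the sides at integer $s$ cancel, and the contributions of the sides at $s\to\pm\infty$ vanish.

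\emph{From $t^-$ to $t^+$.} Write $\tilde a=a/w_t$, and consider the two-parameter family
\[
 \sum_{z\ne y}\tilde a(\sigma_yz)w_t(\sigma_yz)b(z)+\big(\theta_1\tilde a(y)+\theta_2\tilde a(y-1)\big)b(y).
\]
The curve at position $t^+$ is the segment from $(w_t(y),0)$ to $(0,w_t(y-1))$ in the $\theta$-plane. The segment from $(w_t(y-1),0)$ to $(0,w_t(y-1))$ is the curve at position $t^-$ for the row $w_t\circ\sigma_y$. That row is again i.i.d., so the integral over this segment has the same mean as for the row $w_t$.

The third side of the triangle joins $(w_t(y),0)$ to $(w_t(y-1),0)$. The sum over $z\ne y$ involves neither of these two weights. Exchanging them therefore reverses the third side, and the integral over it has mean zero. On the triangle, which has area at most $e^{C\xi}$, the density of $dG^{x_1}\wedge dG^{x_2}$ is at most
\[
 e^{C\xi}|W^a(y-1,y)|\,b_1(y)b_2(y)\le e^{C\xi}m_{t,y}.
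\]

Thus each rectangle and each triangle contributes at most $k\,\E[e^{C\xi}\hat Xm_{t,y}]$. Setting the five disorder variables in $\xi$ equal to zero changes $\hat Xm_{t,y}$ by a factor between $e^{-C\xi}$ and $e^{C\xi}$. By independence and \eqref{expm}, the contribution is therefore at most $Ck\,\E[\hat Xm_{t,y}]$. Now sum over $t$ and $y$ and apply Lemma \ref{crossing}.
\end{proof}

\subsection{Moments}
Let $\tilde G^x$ be $G^x$ with $e$ replaced by $e-1$; for the flat source, $\tilde G=G$. The curve at position $1^-$ takes $G^x$ to $\tilde G^x$, and the curve at position $(n+1)^-$ takes it to $\tilde G^{x-1}$. By (K1), each coordinate has total variation at most $C$ along these two curves. Take $X=G^r-G^0$. It differs by at most $C$ from $\tilde X=\tilde G^r-\tilde G^0$, so Lemma \ref{stokes} gives
\[
 \big|\E[(\tilde G^x-\tilde G^{x-1})\tilde X^{k-1}]\big|\le Ck\,\E(|\tilde X|\vee k)^{k-2}.
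\]
Summing over $1\le x\le r$ and using H\"older's inequality, we get $\|\tilde X\|_k\le C\sqrt{kr}+2k$. Since also $|\tilde X|\le Cr$, in fact $\|\tilde X\|_k\le C\sqrt{kr}$. The maximum of $2^j$ increments of length $2^{-j}r$ then has norm at most $C\sqrt{(k+j)2^{-j}r}$, and dyadic chaining gives \eqref{incr}.

Next take the flat source, $X=G^0-\E G^0$ and $x<0$. The first curve is constant. On the last one, $G^x$ finishes moving before $G^0$ starts. Hence
\[
 \big|\E[(G^x-G^{x-1})X^{k-1}]\big|\le Ck\,\E[\hat X\pi(x,0)].
\]
For $x=0$ the left side is at most $Ck\,\E\hat X$, by Taylor's formula for the $k$th power, since $G^0$ and $G^{-1}$ have the same law and differ by at most $C$. Translations of the environment are mixing, so $\E[(G^x-\E G^x)X^{k-1}]\to0$ as $x\to-\infty$. Summing over $x\le0$ gives
\[
 \E X^k\le Ck\,\E\Big[\hat X\Big(1+\sum_{x<0}\pi(x,0)\Big)\Big].
\]
On the event defining $\pi(x,0)$, the displacements of the two paths differ by at least $|x|$. One of them therefore differs from $a$ by at least $|x|/2$. H\"older's inequality now yields \eqref{onept}. \qed

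\section{Proof of Theorem \ref{main}}

\subsection{Proof Outline}
From Theorem \ref{diffusive} and \eqref{curv} we first deduce that a polymer of length $n$ wanders by $O(n^{2/3})$ and has a free energy deficit of $O(n^{1/3})$. It then suffices to show that a defect placed at random within distance $O(n^{2/3})$ gains much more than $n^{1/3}$. If $f$ is flatter than a parabola at $h$, the local time of the unperturbed path is already enough.

Otherwise we collect a gain of order $n^{1/3}$ from each of about $\log n$ scales. At a given scale we plant two narrow strips of nearly equal free energy, one on each side of the path. The path can use at most one of them. If the defect runs along the other, it pays to switch, because the local time in a narrow strip outweighs the cost of getting there. Planting changes the law of the environment by a bounded density, so such detours occur at a positive rate in the original environment.

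\subsection{Further Preliminaries}
In this subsection $h$, $\alpha$ and $\gamma$ are arbitrary parameters. The \emph{offset} of a site $a=(s,x)$ is $\bar a=x-\alpha s$. For $b=(t,y)$ with $t\ge s$, let $Z(a,b)$ be the point-to-point partition function without tilt or defect, counting the weight at $b$ but not at $a$. Put
\begin{gather*}
 d(a,b)=\bar b-\bar a,\qquad F(a,b)=\log Z(a,b)+h(y-x)-\gamma(t-s),\\
 U_n^\delta(a)=\log\sum_{b:\,t=s+n}e^{F(a,b)+\delta d(a,b)},\qquad
 \lambda(\delta)=f(h+\delta)-\gamma-\alpha\delta .
\end{gather*}
We omit $a$ when it is the origin $o$. The function $\phi_n(\delta)=\E U_n^\delta$ is convex and at most $n\lambda(\delta)$. We write $\mu^\delta$ for the measure on endpoints defined by $U_n^\delta$, and $Y$ for the offset of the endpoint. By \emph{reversal} we mean the symmetry $(s,x)\mapsto(-s,-x)$. It exchanges the two ends of a path, and it preserves all laws except that the weight at the other endpoint is counted. These endpoint weights are of lower order wherever we use it.

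\begin{lemma}\label{station}
If $0<\eta\le1$ and $|h+\delta|+\eta<J$, then
\[
 n\lambda(\delta)\le\E\max(U_n^{\delta+\eta},U_n^{\delta-\eta})+C/\eta .
\]
\end{lemma}

\begin{proof}
Let $b_0$ be the site at time $n$ with offset nearest to $0$. Apply \eqref{incr} with $k=4$ and $r=2^j\eta^{-2}$, $j\ge0$. This shows that $\sup_b\{U_N^\delta(b)-U_N^\delta(b_0)-\eta|\bar b|\}$, over $b$ at time $n$, has mean at most $C/\eta$ for every $N$. Decomposing $U^\delta_{n+N}$ at time $n$, we get
\[
 \phi_{n+N}(\delta)-\phi_N(\delta)\le\E\log\sum_be^{F(o,b)+\delta\bar b+\eta|\bar b|}+C/\eta .
\]
Average over $N=n,2n,3n,\dots$.
\end{proof}

\begin{proposition}\label{moderate}
Let $|\alpha|,|\gamma|\le A$ and $\log n\le\sigma\le\sqrt n$, with $\sigma$ sufficiently large depending on $A$. Suppose that $n\lambda\ge-A\sigma$ everywhere and $n\lambda\le A\sigma$ on $[-8/\sigma,8/\sigma]$. Then the following hold with $C=C(A)$.
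\begin{itemize}
\item[a)] For $|\delta|\le2/\sigma$ and $t\le n$, both $\|U_t^\delta\|_k$ and $\|\max_{s\le n}(U_s^\delta)_+\|_k$ are at most $Ck\sigma$.
\item[b)] Suppose $b=(n,\alpha n)$ is a lattice site, and let $\mu$ be the polymer measure from $o$ to $b$. Then $\|F(o,b)\|_k\le Ck\sigma$, and $\E\mu(|S_t-\alpha t|)\le C\sigma^2$ for all $t\le n$.
\end{itemize}
\end{proposition}

\begin{proof}
a) Fix $t\le n$ and drop it from the notation. Put $R=8/\sigma$,
\[
 s_k(\delta)=\|U^\delta-\phi(\delta)\|_k,\qquad \Sigma=\sup_{|\delta|<R}(1-|\delta|/R)s_k(\delta)<\infty .
\]
Lemma \ref{station}, with $\delta=0$ and $\eta=R/4$, shows that $\phi\ge-C(\sigma+\Sigma)$ at one of the points $\pm R/4$. Since $\phi$ is convex and at most $A\sigma$ on $[-R,R]$, it follows that $|\phi|\le C(\sigma+\Sigma)$ on that interval.

Given $\delta$, let $\theta=1-|\delta|/R$, $\eta=\theta R/2$ and $V=\max_\pm(U^{\delta\pm\eta}-U^\delta)_+$. Then $\|V\|_k\le C(\sigma+\Sigma/\theta)$ and $\mu^\delta(|Y|\ge r/2)\le2e^{V-\eta r/2}$. Therefore
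\[
 \|\mu^\delta(|Y|\ge r/2)\|_{k/2}\le2e^{-\eta r/4}+\min\big\{1,(4\|V\|_k/\eta r)^2\big\}.
\]
The sum over $r$ is at most $C(1+\|V\|_k)/\eta$. By \eqref{onept}, $\theta^2s_k(\delta)^2\le Ck^2+Ck\sigma(\sigma+\Sigma)$. Taking the supremum over $\delta$ gives $\Sigma\le Ck\sigma$, and the first bound follows. Jensen's inequality gives
\[
 U_s^\delta\le\E[U_n^\delta\mid\text{rows}\le s]-\phi_{n-s}(\delta),
\]
so the second bound follows from Doob's inequality.

b) Write $F(x,y)$ for $F$ between offsets $x$ at time $0$ and $y$ at time $n$. We omit the subscript $n$. As $F(0,0)\le U^0$, only the lower tail is at issue.

\emph{Step 1: a tilt at which both signs are good.} Let $X_\pm^\delta$ be $U^\delta$ with the sum restricted to $\pm Y\ge0$. Put $\eta=1/(2\sigma)$. By a) and Jensen's inequality, $\E\mu^{\delta}(|Y|)\le C\sigma^2$ for $|\delta|\le2\eta$. Since $\mu^\delta(Y_-)$ decreases in $\delta$, we have $\E\mu^\delta(Y_-)\le C\sigma^2$ for all $\delta\ge-2\eta$. By convexity $U^{\delta-2\eta}\le U^\delta+2\eta\mu^{\delta-2\eta}(Y_-)$. Lemma \ref{station} at $\delta-\eta$, and \eqref{onept} with $k=2$, therefore give
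\begin{equation}\label{riccati}
 \phi(\delta)\ge-C\sigma,\qquad \operatorname{Var}U^\delta\le C\sigma^2+C\phi'(\delta)_+\qquad(\delta\ge0).
\end{equation}
Let $\delta_1=\inf\{\delta\ge0:\phi'(\delta)\ge\sigma^2\}$. We have $\phi(\delta_1)\le Cn$, while $\phi(\delta)\ge n(\log E_0e^{(h+\delta)S_1}-C)$. So $h+\delta_1\le J-c$.

By \eqref{riccati}, for each $\delta\in[0,\delta_1]$ at least one of $X_\pm^\delta$ exceeds $-C_1\sigma$ with probability at least $0.45$. Call $\delta$ \emph{right-good} or \emph{left-good} accordingly. Reflecting space if necessary, we may assume that $0$ is left-good. Choose a left-good $\delta_2\in[0,\delta_1]$ such that $\delta_2+1/\sigma$ is either right-good or larger than $\delta_1$. In the first case put $\delta=\delta_2+1/\sigma$.

In the second case let $B$ be a large constant. On $[\delta_1+B/\sigma,\delta_1+2B/\sigma]$ we have $\phi\ge B\sigma/2$, so the integral of $\phi'/\phi^2$ over this interval is at most $2/(B\sigma)$. Choose $\delta$ in the interval with $\phi'(\delta)\le2\phi(\delta)^2/B^2$. By \eqref{riccati}, $U^\delta\ge B\sigma/4$ with probability at least $0.9$. As $X_-^\delta\le U^0$, part a) shows that $X_+^\delta\ge0$ with probability at least $0.8$.

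In both cases $\delta_2\le\delta\le\delta_2+C/\sigma$, and
\begin{equation}\label{right}
 X_+^\delta\ge-C\sigma
\end{equation}
has probability at least $0.45$. For a large constant $C_2$, the terms of $X_-^{\delta_2}$ with $Y<-C_2\sigma^2$ are negligible, since their total is at most $U^{-1/\sigma}-C_2\sigma$. On the remaining terms, replacing $\delta_2$ by $\delta$ costs at most $C\sigma$. By reversal, with probability at least $0.35$,
\begin{equation}\label{left}
 F(x,0)-\delta x\ge-C\sigma\quad\text{for some }x\in[0,C_2\sigma^2].
\end{equation}

\emph{Step 2: crossing.} The events \eqref{right} and \eqref{left} are increasing, so by Harris's inequality they hold together with probability at least $0.15$. By (K2), $F(0,0)+F(x,y)\ge F(0,y)+F(x,0)$ for $x,y\ge0$. Adding $\delta(y-x)$, exponentiating and summing over $y\ge0$, we get
\[
 F(0,0)+U^\delta((0,x))\ge X_+^\delta+F(x,0)-\delta x .
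\]
By \eqref{incr} and a), outside an event of probability $0.05$,
\[
 U^\delta((0,x))\le U^\delta+C\sigma\le\max(X_+^\delta,U^0)+C\sigma\le\max(X_+^\delta,0)+C\sigma
\]
for all $x\in[0,C_2\sigma^2]$. Hence $F(0,0)\ge-C\sigma$ with probability at least $0.1$.

\emph{Step 3: the tail.} Let $\tilde U_t$ be the line-to-point free energy from time $t$ to $b$. By reversal it obeys the bounds in a). The paths from $o$ to $b$ whose offset leaves $[-C_3\sigma^2,C_3\sigma^2]$ have free energy at most
\[
 \log(2n)+\max_{t,\pm}U_t^{\pm1/\sigma}+\max_t\tilde U_t-C_3\sigma .
\]
So for $C_3$ large, the paths that stay in this interval have free energy at least $-C\sigma$ with probability at least $0.05$. Translates of this event by multiples of $\lceil3C_3\sigma^2\rceil$ are independent. With probability $1-e^{-cr}$ there is therefore an $x\in[0,Cr\sigma^2]$ with $F(x,x)\ge-C\sigma$. By \eqref{incr}, $|F(x,x)-F(0,0)|\le r\sigma$ for all $x$ in that range, except with probability $Ce^{-cr}$. This proves $\|F(0,0)\|_k\le Ck\sigma$. Finally,
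\[
 \sigma^{-1}\mu(|S_t-\alpha t|)\le\log\mu\big(e^{|S_t-\alpha t|/\sigma}\big)\le\log2+\max_\pm U_t^{\pm1/\sigma}+\tilde U_t-F(0,0),
\]
and the right side has mean at most $C\sigma$.
\end{proof}

From now on we fix $u>0$ and a pair $(h,\alpha)$ satisfying \eqref{curv}, and we take $\gamma=f(h)$. Thus $0\le\lambda(\delta)=O(\delta^2)$. Let $o_s=(s,\lfloor\alpha s\rfloor)$. For $y\in\Z$, \emph{line $y$} is the set of sites $o_s+(0,y)$, and $F_y$ denotes $F$ with the defect placed on line $y$. Note that $F_y\ge F$.

\begin{lemma}\label{criterion}
Suppose there are $n$ and a finite set $\mathcal Y\subset\Z$ such that
\begin{equation}\label{goal}
 \frac1{|\mathcal Y|}\sum_{y\in\mathcal Y}\E F_y(o_s,o_{s+n})\ge1\qquad\text{for all }s\ge0 .
\end{equation}
Then $\liminf_NN^{-1}\E\log Z_N^{h,u}\ge f(h)+1/n$, and $\liminf_NN^{-1}\E\mu_N^{h,u}(L_N)>0$.
\end{lemma}

\begin{proof}
Concatenating paths, for each $j$ there is a $y\in\mathcal Y$ with $\E F_y(o_0,o_{jn})\ge j$. Translate by $-y$. Moving the starting point back to the origin costs $O(1)$ by (K1). Extending the length from $jn$ to any $N<(j+1)n$ costs $O(1)$ by Jensen's inequality. The last claim follows from convexity in $u$.
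\end{proof}

\subsection{The Flat Case}
Suppose first that $\liminf_{\delta\to0}\lambda(\delta)/\delta^2=0$. Given $\epsilon>0$, choose a very small $\delta_0\ne0$ with $\lambda(\delta_0)\le\epsilon\delta_0^2$. Then $0\le\lambda\le\epsilon\delta_0^2$ between $0$ and $\delta_0$. Put $\sigma=16/|\delta_0|$ and $n=\lfloor\sigma^3/256\epsilon\rfloor$.

Apply Proposition \ref{moderate} with the parameters $h+\delta_0/2$ and $\gamma+\alpha\delta_0/2$, and with the slope of the segment from $o_s$ to $o_{s+n}$. Its hypotheses hold with $A$ independent of $\epsilon$. The change of parameters alters $F(o_s,o_{s+n})$ by $O(1)$ and leaves the polymer measure unchanged. So $\E F(o_s,o_{s+n})\ge-C\sigma$, and on average the path spends half its time on the lines in $\mathcal Y=\{|y|\le C\sigma^2\}$. By Jensen's inequality the left side of \eqref{goal} is at least
\[
 -C\sigma+c\beta un/\sigma^2\ge(c\beta u/\epsilon-C)\sigma .
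\]
For small $\epsilon$ this proves \eqref{goal}.

\subsection{Estimates Uniform in the Endpoints}
For the rest of the proof we may assume that $c\delta^2\le\lambda(\delta)\le C\delta^2$ for small $\delta$. Then Proposition \ref{moderate} applies with $\sigma=n^{1/3}$ to every slope within $O(n^{-1/3})$ of $\alpha$. In particular, if $b$ is $n$ steps later than $a$ and $|d(a,b)|=O(n^{2/3})$, then
\begin{equation}\label{ptp}
 \|F(a,b)\|_k\le Ckn^{1/3},\qquad \E\mu(|\bar S_t-\bar a|)\le Cn^{2/3}.
\end{equation}
Here $\mu$ is the polymer measure from $a$ to $b$, and $\bar S_t=S_t-\alpha t$. For bounded $n$ the first bound is immediate from \eqref{expm}. Fix $\delta_*\geq 1$ so that $F(a,b)\ge-\delta_*n^{1/3}/2$ with probability at least $0.9$ whenever $|d(a,b)|\le2n^{2/3}$. Put $\kappa=\delta_*+1$.

\begin{lemma}\label{uniform}
Let $n$ be large, and let $\mathcal B$ be the set of sites with time in an interval of length $n$ and offset in an interval of length $n^{2/3}$. There is a random variable $\Xi\ge0$ with $\E e^{c\Xi}\le2$ such that for all $a\in\mathcal B$:
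\begin{itemize}
\item[a)] $F(a,b)\le n^{1/3}\Xi-\kappa n^{-1/3}|d(a,b)|$ if $b$ is at most $n$ steps later than $a$;
\item[b)] $F(a,b)\ge-n^{1/3}\Xi$ if $b$ is between $n/2$ and $n$ steps later and $|d(a,b)|\le n^{2/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
We can join each $a\in\mathcal B$ to the past by a chain $a_0,a_1,\dots,a_j=a$ as follows. The site $a_i$ belongs to a deterministic net of at most $C2^{5i/3}$ sites. The link from $a_i$ to $a_{i+1}$ has duration of order $2^{-i}n$ and offset change $O((2^{-i}n)^{2/3})$. The total duration is at most $n/8$. By \eqref{ptp}, the maximum of $|F|$ over the links of level $i$ has norm at most $C(k+i)(2^{-i}n)^{1/3}$. Hence $F(a_0,a)\ge-n^{1/3}\Xi$ for all $a$, with $\|\Xi\|_k\le Ck$. In the same way we can join $a$ to the future.

For b), join $a$ to the future and $b$ to the past, and use \eqref{ptp} for the boundedly many pairs of outer endpoints. For a), use $F(a,b)\le F(a_0,b)-F(a_0,a)$. Then bound $F(a_0,b)$ by Proposition \ref{moderate}a) with length $2n$, $\sigma=n^{1/3}/\kappa$ and $\delta=\pm1/\sigma$.
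\end{proof}

Let $m$ be a large integer, depending on $u$ and on the model, and let $\tau$ be an integer that is very large compared with $m$. \emph{Until the end of Section \ref{detours} we measure time in units of $\tau$, offsets in units of $\tau^{2/3}$, and free energies in units of $\tau^{1/3}$.} The \emph{weight} of a set of paths means its free energy in these units. Terms $o(1)$ refer to $\tau\to\infty$ with $m$ fixed, and the constants $C,c$ do not depend on $m$. Put
\[
 T_1=m^{20},\qquad T_2=m^{30},\qquad T_3=m^{33},\qquad D=T_3^{2/3}=m^{22}.
\]

Choose an origin for time and offset. Call the environment \emph{typical} about this origin if the following hold for all sites $a,b$ with times in $[-T_3,T_3]$.
\begin{itemize}
\item[(U)] If $1\le\ell\le2T_3$ is an integer and $b$ is at most $\ell$ later than $a$, then
\[
 F(a,b)\le(m+|\bar a|)^{1/1000}\ell^{1/3}-\kappa|d(a,b)|\ell^{-1/3}.
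\]
\item[(L)] If $|\bar a|,|\bar b|\le m^{40}$, $b$ is $\ell\ge1$ later than $a$, and $|d(a,b)|\le\ell$, then
\[
 F(a,b)\ge-m^{1/10}\big(\ell^{1/3}+d(a,b)^2/\ell\big).
\]
\item[(B)] If $|\bar a|\le m^{40}$, then $|v(a)|\le\log^2\tau$.
\end{itemize}
By Lemma \ref{uniform} and a union bound, the environment is typical except with probability $e^{-m^c}$. For (L), divide the segment from $a$ to $b$ into $\lceil8|d|^3/\ell^2\rceil$ equal pieces. For $|\bar a|\le m^{40}$, the first coefficient in (U) is at most $m^{1/10}$.

We will split paths at a number of sites that is bounded in terms of $m$. The sum over the positions of these sites can be replaced by a maximum at cost $o(1)$. Indeed, a bounded region contains polynomially many sites in $\tau$, and outside it our bounds decay exponentially.

We will also \emph{cut} a path where one of its steps jumps across a given offset, say at the site $(s,x)$. That is, we replace it by one path ending at $(s,x)$ and another starting at $(s-1,x)$. By \eqref{tails}, $p(z'-z)\le Cp(x-z)p(z'-x)$ when $x$ lies between $z$ and $z'$. So under (B), cutting costs $o(1)$ in upper bounds.

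\subsection{A Strip in Which the Defect Has a Large Effect}
The \emph{strip} is the set of sites with time in $(0,T_1]$ and offset in $[-D/2,D/2]$. Its \emph{core} is the part with offset in $[-2m^{1/2},2m^{1/2}]$. Its \emph{window} $\mathcal W$ is the set of lines with offset in $[-3m,3m]$. A \emph{slab} is the set of sites with time in $(j,j+1]$, for an integer $j$.

Let $M(\rho)$ be the weight of all paths from time $0$ to time $T_1$ inside the strip, with free endpoints, when they receive an extra $\rho$ per unit time spent in the window. Let $M_y$ be the weight of the same paths with the defect on line $y$ instead.

\begin{proposition}\label{strip}
There are a law $\hat Q$ for the disorder in the strip and a constant $M_*\ge0$ such that, $\hat Q$-almost surely,
\begin{equation}\label{boost}
 M_*-1\le M(0)_+\le M_*,\qquad \frac1{|\mathcal W|}\sum_{y\in\mathcal W}M_y\ge M_*-1+m^{16}.
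\end{equation}
With respect to $Q$, the law $\hat Q$ has density at most $m^{29T_1+22}$. Its marginal on each slab has density at most $m^{51}$, and its marginal off the core has density at most $m^{22}$.
\end{proposition}

\begin{proof}
\emph{Step 1: one slab.} Let $|\delta|\le\delta_*$, and write $U^\delta(a)$ for the tilted point-to-line weight over one unit of time. Consider the polymer of duration $m^6$ between two sites of offset $o(1)$. By \eqref{ptp}, with probability at least $1/2$, its paths that have offset at most $m^{12}$ in absolute value at all integer times have weight at least $-Cm^2$. The tilt telescopes along a path. So on this event $U^\delta(a)\ge-Cm^{-4}$ for some $a$ at an integer time in $[0,m^6)$ with $|\bar a|\le m^{12}$.

Divide these sites into $Cm^{28}$ intervals of length $m^{-10}$. By \eqref{incr}, $U^\delta$ oscillates by at most $m^{-4}$ on each of them, except with probability $e^{-cm^2}$. Therefore, for a fixed site $a$,
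\[
 Q(U^\delta(a)\ge-Cm^{-4})\ge cm^{-28}.
\]

Let $F^*(a,b)$ be $F(a,b)$ restricted to paths whose offset stays within $m^{1/2}$ of $\bar a$. By (U) with $\ell=1$ and $\kappa=\delta_*+1$, the other paths have tilted weight at most $-m^{1/2}/3$, except with probability $e^{-m^c}$. Let $\mathcal A_\pm^\delta(a)$ be the event that some $b$, one unit later than $a$, satisfies
\[
 \pm d(a,b)\ge0,\qquad F^*(a,b)+\delta d(a,b)\ge-m^{-3}.
\]
For each $|\delta|\le\delta_*$, at least one of the two events has probability at least $m^{-29}$. The two sets of $\delta$ for which this happens are closed. By the choice of $\delta_*$ they contain $\delta_*$ and $-\delta_*$ respectively. Hence some $\delta$ belongs to both, and we fix it.

\emph{Step 2: a chain.} Start from a site $a_0$ of offset $o(1)$ at time $0$. Given $a_j$, condition slab $j$ on $\mathcal A_+^\delta(a_j)$ if $\bar a_j\le0$, and on $\mathcal A_-^\delta(a_j)$ otherwise. Let $a_{j+1}$ be a site that witnesses the event, chosen by a fixed rule. Then $|\bar a_j|\le m^{1/2}$ for all $j$, so only the core is affected. Call the resulting law $\tilde Q$. Given the past, each slab has density at most $m^{29}$.

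The paths along the chain stay in the core, and their weight is at least $-T_1m^{-3}-2\delta_*m^{1/2}\ge-2m^{17}$. Put $\rho=\beta u\tau^{2/3}/|\mathcal W|$, which is about $\beta u/6m$. Then by H\"older's inequality,
\begin{equation}\label{Mrho}
 \frac1{|\mathcal W|}\sum_{y\in\mathcal W}M_y\ge M(\rho)\ge\rho T_1-2m^{17}\ge cm^{19}.
\end{equation}

\emph{Step 3: comparison with a repulsive window.} By the density bounds, with $\tilde Q$-probability at least $1/2$ the following two statements hold in the strip. First, (U) holds with $\ell=1$ inside each slab. Second, (U) holds for all $\ell$ for paths that avoid the core. On this event $M(0)\le m^{21}-1$, and we now bound $M(-m)$.

Consider a slab in which a path visits the core. If the path stays in the window, its weight there is at most $m^{1/10}-m$. If not, its offset changes by at least $2m$, and its weight is at most $3m^{1/10}-2m$. In both cases the weight is at most $-m/2$. A run of $\ell$ consecutive slabs in which it avoids the core has weight at most
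\[
 m^{1/10}\ell^{1/3}\le m^{-6/5}\ell+m^{3/4}.
\]
The number of maximal runs exceeds the number of slabs of the first kind by at most one. So $M(-m)\le m^{94/5}+m$. By convexity and \eqref{Mrho},
\[
 M(\rho)-M(0)\ge\frac\rho{\rho+m}\big(M(\rho)-M(-m)\big)\ge cm^{17}.
\]
Thus $M(\rho)\ge M(0)_++m^{16}$. On this event $\lfloor M(0)_+\rfloor$ takes at most $m^{21}$ values. One of them, which we call $M_*-1$, occurs together with the event with probability at least $m^{-22}$. Let $\hat Q$ be $\tilde Q$ conditioned on that intersection.
\end{proof}

\subsection{Detours}\label{detours}
Let $\mu$ be the polymer measure without defect from $o_s$ to $o_{s+n}$, where $\tau\ge\sqrt n$. Put
\[
 F^0=F(o_s,o_{s+n}),\qquad F^-(a)=F(o_s,a),\qquad F^+(a)=F(a,o_{s+n}).
\]
Fix a \emph{center} $z$, which we use as the origin of time and offset, such that $[-T_3,T_3]$ lies in the time range of the polymer. Place two copies of the strip at offsets $\pm D$ (up to rounding, so that they are lattice translates), with windows $\mathcal W_\pm$.

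\begin{definition}\label{def}
A path has a \emph{detour at $z$} if the following hold for one of the two windows $\mathcal W_\pm$. Here $a$ and $b$ are the positions of the path at times $-T_2$ and $T_2$.
\begin{itemize}
\item[(i)] Throughout $[-T_2,T_2]$, the distance from the path to every line of the window lies between $D/2$ and $5D$.
\item[(ii)] The average of $F_y(a,b)-F(a,b)$ over the lines $y$ of the window is at least $1$.
\end{itemize}
\end{definition}

Let $v^z$ be obtained from $v$ by replacing the disorder in the two strips by independent samples from $\hat Q$. Let $\mu^z$ be the polymer measure in $v^z$. Call $z$ \emph{regular} if $v$ is typical about $z$ and $v^z$ satisfies three conditions: (B); (U) with $\ell=1$ inside each slab of $(0,T_1]$; and (U) with $\ell=T_1$ for paths in $[0,T_1]$ that avoid both cores. By Proposition \ref{strip}, $z$ fails to be regular with probability at most $1/m$. Regularity depends only on the rows in $(-T_3,T_3]$ and on the two samples.

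Let $C_4$ be a constant, to be chosen in Section \ref{coarse}. Call $z$ \emph{active} if it is regular and there are sites $c_\pm$ at times $\pm T_3$, with $|\bar c_\pm|\le C_4D$, such that $\mu(\text{the path visits }c_-\text{ and }c_+)\ge n^{-3}$.

\begin{proposition}\label{plant}
Let $\mathcal C_z$ be the set of paths whose offset at time $0$ lies in $[-D/10,D/10]$. If $z$ is active, then
\[
 \mu^z(\text{detour at $z$ in the environment }v^z)\ge\mu(\mathcal C_z)-n^{-2}.
\]
\end{proposition}

\begin{proof}
We may assume $\mu(\mathcal C_z)\ge n^{-2}$. Put $\Delta=m^{11.2}$.

\emph{Step 1: the outer free energies are nearly constant.} Let $F^-_0=F^-(c_-)$ and $F^+_0=F^0-F^-_0$. Since $z$ is active, $F^-(c_-)+F(c_-,c_+)+F^+(c_+)\ge F^0-o(1)$. So (U) gives $F^+(c_+)\ge F_0^+-Cm^{11.1}$. Let $a$ be a site with time in $[-T_2,T_2]$ and $|\bar a|\le3D$. Joining $c_-$ to $a$ and $a$ to $c_+$ by (L), we get $F^\pm(a)\ge F_0^\pm-Cm^{11.1}$. Since $F^-(a)+F^+(a)\le F^0$, it follows that in the environment $v$,
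\begin{equation}\label{outer}
 |F^\pm(a)-F_0^\pm|\le\Delta .
\end{equation}

\emph{Step 2: paths near the strips are steady.} Let $\mathcal T$ be the set of paths that visit the \emph{zone} $[0,T_1]\times[-2D,2D]$. Call such a path \emph{steady} if its offset oscillates by at most $D/3$ during $[-T_2,T_2]$.

Split a path of $\mathcal T$ into three pieces, at its first entrance $a$ to the zone and its last exit $b$. If it enters or leaves through a lateral side, we cut it there. The first and last pieces use no disorder from the strips. By \eqref{outer}, for given $a$ and $b$ they have weights at most $F_0^-+\Delta$ and $F_0^++\Delta$.

Suppose the first piece is at distance at least $D/10$ from $\bar a$ at some time in $[-T_2,T_1]$. Cut it where it last crosses that distance, and apply \eqref{outer} and (U) with $\ell=2T_2$. Its weight is then at most
\[
 F_0^-+\Delta+m^{1/10}(2T_2)^{1/3}-\tfrac{D}{10}(2T_2)^{-1/3}+o(1)\le F_0^-+\Delta-m^{12}/20 .
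\]
The same applies to the last piece.

Now consider the middle piece in $v^z$. If its oscillation is $r\ge D/10$, apply (U) in each slab. Its weight is at most $(T_1+2)(m+2D+r)^{1/1000}-r\le-r/2$. If its oscillation is less than $D/10$ and it visits a core, then it crosses that strip from time $0$ to time $T_1$ without leaving it, and its weight is at most $M_*$. Otherwise it avoids both cores, and its weight is at most $m^7$.

For a path that is not steady, one of the three pieces has a displacement of at least $D/10$ as above. Hence, in $v^z$,
\begin{equation}\label{weights}
 \begin{aligned}
 \text{weight of }\mathcal T&\le F^0+M_*+3\Delta,\\
 \text{weight of the unsteady paths of }\mathcal T&\le F^0+M_*+3\Delta-m^{12}/20 .
 \end{aligned}
\end{equation}
The same bounds hold in $v$, with $0$ in place of $M_*$.

\emph{Step 3: the mass of the steady paths.} Let $\mathcal C'$ be the set of steady paths in $\mathcal C_z$. By \eqref{weights} in $v$, we have $\mu(\mathcal C')\ge\mu(\mathcal C_z)-n^{-4}$. Paths in $\mathcal C'$ avoid both strips. Thus $\mathcal C'$ and $\mathcal T^c$ are disjoint sets whose weights are the same in $v$ and in $v^z$, and it follows that $\mu^z(\mathcal T)\ge\mu(\mathcal C')$.

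The total weight in $v^z$ is at least $F^0+M_*-3\Delta$. If $M_*\le1$, this follows by using the paths of $\mathcal C'$. If $M_*>1$, it follows from \eqref{boost} and \eqref{outer} by crossing a strip. So by \eqref{weights} the unsteady paths of $\mathcal T$ have $\mu^z$-mass at most $n^{-4}$. The steady ones therefore have mass at least $\mu(\mathcal C_z)-n^{-2}$.

\emph{Step 4: every steady path has a detour.} Condition (i) holds for one of the windows, because the windows are $2D$ apart and the path oscillates by at most $D/3$. Let $a,b$ be as in Definition \ref{def}; both have offset in $[-3D,3D]$. By \eqref{weights}, the total weight in $v^z$ is at most $F^0+M_*+3\Delta+o(1)$. So \eqref{outer} gives
\[
 F(a,b)\le M_*+6\Delta\qquad\text{in }v^z .
\]
On the other hand, we can join $a$ to any entrance of the strip and any exit of the strip to $b$. These connections use only unchanged rows. By (L) they cost at most $Cm^{1/10}(T_2^{1/3}+D^2/T_2)\le m^{15}$. By \eqref{boost}, the average of $F_y(a,b)$ over the window is at least $M_*-1+m^{16}-m^{15}$. This proves (ii).
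\end{proof}

\subsection{Coarse Graining}\label{coarse}
We return to unscaled units. Put $T=T_3\tau$, suppose that $R=n/T$ is an even integer, and measure time from $s$. The \emph{centers of level $\tau$} have times $jT$ with $j$ odd. Their offsets lie on a grid of spacing $T^{2/3}/10$ and are at most $C_5n^{2/3}$ in absolute value. Each center has its own independent pair of samples from $\hat Q$.

\begin{lemma}\label{many}
The constants $C_4,C_5$ can be chosen independently of $m$ so that
\[
 \sum_z\E\big[\mu(\mathcal C_z)1_{\{z\text{ active}\}}\big]\ge R/4 .
\]
\end{lemma}

\begin{proof}
Divide the offsets at time $jT$ into cells of length $T^{2/3}$. Let $\xi_{j,i}$ be the positive part of the supremum of
\[
 T^{-1/3}F(a,b)+T^{-2/3}|d(a,b)|
\]
over $a$ in cell $i$ at time $jT$ and $b$ at time $(j+1)T$. For $j$ odd, let $\chi_{j,i}$ be the indicator that some center in or next to cell $i$ is not regular; for $j$ even let $\chi_{j,i}=0$. Put $\zeta_{j,i}=\xi_{j,i}+\chi_{j,i}\log m$. We use Lemma \ref{uniform}, H\"older's inequality, and the independence of disjoint time blocks of length $2T$. They give a $\theta>0$, independent of $m$, such that
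\begin{equation}\label{union}
 \E\sum_{(i_j)}\exp\Big(\theta\sum_j\big(\zeta_{j,i_j}-\tfrac12|i_{j+1}-i_j|\big)\Big)\le C^R ,
\end{equation}
where the sum is over sequences of cells with $i_0$ fixed.

For a path, let $i_j$ be its cell at time $jT$ and let $d_j$ be its change of offset in the next $T$ steps. Put
\[
 \Psi=\sum_j\big(\tfrac12T^{-2/3}|d_j|+\chi_{j,i_j}\log m\big).
\]
By Jensen's inequality, $T^{1/3}\mu(\Psi)\le\log\mu(e^{T^{1/3}\Psi})$. We bound the right side by summing over the positions at the times $jT$ and using the definition of $\xi$. Since $\sum_ix_i^{T^{1/3}}\le(\sum_ix_i^\theta)^{T^{1/3}/\theta}$, \eqref{union} gives
\[
 T^{1/3}\E\mu(\Psi)\le CR\log T+CRT^{1/3}-\E F^0 .
\]
By \eqref{ptp}, $\E\mu(\Psi)\le CR$.

Now choose $j$ uniformly among the $R/2$ odd indices, and sample the environment and the path. By the last bound and \eqref{ptp}, for large $C_4$, $C_5$ and $m$ the following hold with probability at least $3/4$:
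\[
 |d_{j-1}|,|d_j|\le(C_4-1)T^{2/3},\qquad \chi_{j,i_j}=0,\qquad |\bar S_{jT}|\le C_5n^{2/3}/2 .
\]
On this event the pair of positions at times $(j\pm1)T$ takes at most $Cn^{4/3}$ values. So it has $\mu$-probability at least $n^{-3}$, except on an event of probability $o(1)$. When all this occurs, the center $z$ nearest to the path at time $jT$ is active, and the path lies in $\mathcal C_z$.
\end{proof}

The law of $v^z$ has density at most $m^{58T_1+44}$ with respect to $Q$. Proposition \ref{plant} and Lemma \ref{many} therefore give, in the original environment,
\begin{equation}\label{count}
 \sum_z\E\mu(\text{detour at }z)\ge c(m)\,n/\tau .
\end{equation}
By (i), a path has detours at only boundedly many centers with a given time. So \eqref{count} also bounds from below the expected number of times $jT$ at which the path has a detour, after decreasing $c(m)$.

\subsection{Final Steps}
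Fix $m$ as above. Take $n=2T_3100^{i_0}$ with $i_0$ large, and use all levels $\tau=100^i$ with $n^{1/2}\le\tau\le n^{3/4}$. There are at least $c\log n$ of them. Let $\mathcal Y=\{|y|\le2C_5n^{2/3}\}$, which contains all the windows.

For each path, each level, and each time at which the path has a detour, select one detour and its window. For $y\in\mathcal Y$, let $\mathcal I(S,y)$ be the set of time intervals of the selected detours whose window contains $y$. These intervals are disjoint. This is clear within one level. For different levels it follows from (i), because the ranges of distances $[\frac12D\tau^{2/3},5D\tau^{2/3}]$ are disjoint.

For a time interval $I$, let $\Gamma_y(I,S)=F_y(a,b)-F(a,b)$, where $a,b$ are the positions of $S$ at the ends of $I$. For a \emph{fixed} family $\mathcal I$ of disjoint intervals, the Markov property gives
\[
 \mu\Big(\exp\sum_{I\in\mathcal I}\Gamma_y(I,S)\Big)\le\exp\big(F_y(o_s,o_{s+n})-F^0\big).
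\]
At most $n$ different intervals occur. Multiply by $n^{-2|\mathcal I|}$ and sum over all families; the sum of these factors is at most $e$. For each path, keep only the term $\mathcal I=\mathcal I(S,y)$. Jensen's inequality then gives
\[
 F_y(o_s,o_{s+n})\ge F^0-1+\mu\Big(\sum_{I\in\mathcal I(S,y)}\big(\Gamma_y(I,S)-2\log n\big)\Big).
\]

Now sum over $y\in\mathcal Y$. By (ii), each selected detour of level $\tau$ contributes at least $|\mathcal W|(\tau^{1/3}-2\log n)\ge\tau$. By \eqref{count}, each level contributes at least $c(m)n$ in expectation. With \eqref{ptp} we obtain, uniformly in $s$,
\[
 \frac1{|\mathcal Y|}\sum_{y\in\mathcal Y}\E F_y(o_s,o_{s+n})\ge c(m)\,n^{1/3}\log n-Cn^{1/3}.
\]
For large $n$ this is \eqref{goal}. Since $u>0$ was arbitrary, Lemma \ref{criterion} completes the proof of Theorem \ref{main}. \qed

\end{document}
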